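\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
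\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\smat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\numberwithin{equation}{section}
\title[A \(p\)-adic Tunnell--Saito theorem]{On a \(p\)-adic Tunnell--Saito theorem for \(\GL_2(\mathbb Q_p)\)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let \(p\ge5\), let \(L/\Qp\) be a quadratic extension, and let \(V\) be a two-dimensional representation of \(G_{\Qp}\) with cyclotomic determinant and absolutely irreducible reduction. For every character \(\chi\) of \(L^\times/\Qp^\times\), we identify \(H^1(L,V\otimes\chi)\) with the space of linear maps from the \(\chi\)-eigenspace of the \(p\)-adic local Langlands representation \(\Pi(V)\) to that of its Jacquet--Langlands transfer. The Tate pairing becomes the determinant. This holds integrally, modulo \(p\), and in families. It follows that the Bloch--Kato subspace selects a line in exactly one of the two eigenspaces. For newforms of weight two that are special at some prime other than \(p\), we show that this alternative is the Tunnell--Saito dichotomy. We also express the localization at \(p\) of Heegner classes in terms of \(p\)-adic toric periods.
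\end{abstract}
\maketitle

\section{Introduction}

Let \(L/\Qp\) be a quadratic field extension, and let \(D\) be the quaternion division algebra over \(\Qp\). The compact torus \(T=L^\times/\Qp^\times\) embeds in both \(G=\PGL_2(\Qp)\) and \(G'=D^\times/\Qp^\times\). Let \(\pi\) be an infinite-dimensional irreducible smooth complex representation of \(G\), and let \(\pi'\) be its Jacquet--Langlands transfer, taken to be zero outside the discrete series. Tunnell \cite{Tunnell} and Saito \cite{Saito} prove that, for every smooth character \(\chi\) of \(T\),
\begin{equation}\label{eq:TS}
 \dim\Hom_T(\pi,\chi)+\dim\Hom_T(\pi',\chi)=1,
\end{equation}
and that a local root number decides which term is nonzero.

With \(p\)-adic or mod \(p\) coefficients, the literal analogue of \eqref{eq:TS} breaks down. Morra \cite{Morra} and Dospinescu \cite{Dos}, following a question of Harris, show that the equivariant linear forms vanish for \(\GL_2(\Qp)\). Liu--Wang--Yang \cite{LWY} prove the mod \(p\) vanishing for ramified tori over any \(p\)-adic field and deduce that invariant multilinear forms vanish, extending \cite{Fan}. Passing from linear forms to eigenvectors does not restore the dichotomy: Chen--Wang \cite{CW} show that a supersingular representation of \(\GL_2(\Qp)\) contains \emph{every} \(\chi\) exactly twice, and they prove a Banach analogue. Restriction to ramified tori is also used in \cite{Zhao,DLLM} to study Gelfand--Kirillov dimension and finite length. These results leave open what the eigenspaces mean on the Galois side, and what becomes of the dichotomy.

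We answer both questions in the supersingular case. Assume \(p\ge5\), and let \(\varepsilon\) be the cyclotomic character. Let \(\Lambda\) be a complete local noetherian \(\ZZ_p\)-algebra with a sufficiently large finite residue field. Let \(V\) be a continuous representation of \(G_{\Qp}\) on \(\Lambda^2\), with determinant \(\varepsilon\) and absolutely irreducible reduction. Write \(\Pi(V)\) for the representation of \(G\) attached to \(V\) by Colmez \cite{Colmez}. Scholze's functor \(\cS^1\) \cite{Scholze} gives the representation
\[
 \JL(V)=\Hom_{\Lambda[G_{\Qp}]}\bigl(V^*,\cS^1(\Pi(V))\bigr)
\]
of \(G'\). Let \(\chi:T\to\Lambda^\times\) be a continuous character, viewed also as a character of \(G_L\) by class field theory. Conjugation by an element \(\tau\in G_{\Qp}\smallsetminus G_L\) inverts \(\chi\). Hence local duality gives a perfect symmetric pairing
\[
 \langle y,y'\rangle=\inv_L(y\cup y'^{\,\tau})
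 \qquad\text{on }H^1(L,V\otimes\chi).
\]
A superscript \(\chi\) denotes the \(\chi\)-eigenspace of \(T\).

\begin{theorem}\label{thm:main}
The \(\Lambda\)-modules \(\Pi(V)^\chi\) and \(\JL(V)^\chi\) are free of rank two. Restriction to a CM point of the Gross--Hopkins period domain defines an isomorphism
\[
 c:\Hom_\Lambda\bigl(\Pi(V)^\chi,\JL(V)^\chi\bigr)
 \xrightarrow{\ \sim\ }H^1(L,V\otimes\chi),
\]
compatible with change of \(\Lambda\). In suitable bases, \(\langle c(u),c(u)\rangle=\det u\) for all \(u\).
\end{theorem}

The assertion about \(\Pi(V)^\chi\) comes from \cite{CW}. The extension \(L\) may be ramified or unramified, and there is no genericity or de Rham hypothesis. The theorem says that the two eigenspaces are the half-spin modules of the quadratic space \(H^1(L,V\otimes\chi)\).

\medskip
\noindent
\textbf{The dichotomy.}
Take \(\Lambda\) to be the ring of integers of a \(p\)-adic field, and invert \(p\). The Lagrangian subspaces for the determinant on \(\Hom(A,B)\), where \(A\) and \(B\) are planes, form two families:
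\begin{equation}\label{eq:rulings}
 \Hom(A/a,B)\quad(a\subset A\text{ a line}),
 \qquad
 \Hom(A,b)\quad(b\subset B\text{ a line}).
\end{equation}

\begin{corollary}\label{cor:dichotomy}
Suppose that \(V\otimes\chi\) is a de Rham representation of \(G_L\). Then exactly one of the following holds, and the line in question is unique.
\begin{itemize}
\item[\((+)\)] \(H^1_f(L,V\otimes\chi)=c\bigl(\Hom(\Pi(V)^\chi/a,\JL(V)^\chi)\bigr)\) for a line \(a\subset\Pi(V)^\chi\).
\item[\((-)\)] \(H^1_f(L,V\otimes\chi)=c\bigl(\Hom(\Pi(V)^\chi,b)\bigr)\) for a line \(b\subset\JL(V)^\chi\).
\end{itemize}
\end{corollary}

Let \(f\) be a newform of weight two and trivial character, with local component \(\pi_p\) at \(p\). Let \(r_f\) be its \(p\)-adic Galois representation, with determinant \(\varepsilon\). Assume that \(V=r_f|_{G_{\Qp}}\) has absolutely irreducible reduction and that \(\chi\) has finite order.

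\begin{theorem}\label{thm:classical}
Suppose that \(f\) is special at some prime \(\ell\ne p\). If \(\chi\) occurs in \(\pi_p\), then \((+)\) holds. If \(\chi\) occurs in \(\pi_p'\), then \((-)\) holds, and \(b\) is the \(\chi\)-eigenline of a copy of \(\pi'_p\) in \(\JL(V)\).
\end{theorem}

\medskip
\noindent
\textbf{Heegner classes.}
Suppose only that \(f\) is discrete series at a prime \(\ell\ne p\). Let \(K\) be an imaginary quadratic field with \(K_p=L\) in which \(\ell\) does not split, and let \(\xi\) be a ring class character with component \(\chi\) at \(p\). In \S\ref{subsec:heegner} we define a toric period \(\theta_\xi\in(\Pi(V)^\chi)^*\) and a map \(z_\xi:\JL(V)^\chi\to H^1(K,r_f\otimes\xi)\). On smooth vectors, these are Waldspurger's period and the Kummer class of a Heegner point.

\begin{theorem}\label{thm:heegner}
We have \(\loc_pz_\xi(b)=c(\theta_\xi\otimes b)\) for all \(b\in\JL(V)^\chi\). If \(\theta_\xi\ne0\), then \(z_\xi\) is injective, and the image of \(H^1(K,r_f\otimes\xi)\) in \(H^1(L,V\otimes\chi)\) is the Lagrangian attached to the line \(\ker\theta_\xi\).
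\end{theorem}

The proof of Theorem~\ref{thm:main} has three steps. First, the localization formula and global reciprocity show that \(c\) sends pure tensors to isotropic vectors. We obtain enough periods for this by the method of Vatsal \cite{Vatsal} and Cornut--Vatsal \cite{CV}. Second, no nonzero vector of \(\JL(V)^\chi\) is killed by \(c\) modulo \(p\). Here we adapt the level raising argument of Bertolini--Darmon \cite{BD}. Third, we compute the equivariant self-intersection of the CM point. It equals \(\pm2\), and this forces \(c\) to be an isomorphism.

The expectation that periods carry a Clifford action comes from relative Langlands duality \cite{BSV} and from the work of S.~Liu and Z.~Wang over function fields \cite{LW}. Mazur--Rubin \cite{MR} use the relative position of Lagrangians as a substitute for root numbers. Formal CM points enter local Iwasawa theory in the proof of Rubin's conjecture by Burungale--Kobayashi--Ota \cite{BKO}. The closest result on the Galois side is the sign decomposition of \cite{BKNO} for symplectic self-dual representations of rank two. Theorem~\ref{thm:main} concerns the rank four representation \(V\otimes\Ind\chi\).

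\bigskip

We construct \(c\) and compute the self-intersection in \S\ref{sec:local}. The global arguments occupy \S\ref{sec:global}. Theorem~\ref{thm:main} is proved in \S\ref{sec:proof}, and the other results in \S\ref{sec:applications}.

\section{Restriction to a CM point}\label{sec:local}

Let \(E/\Qp\) be a finite extension with ring of integers \(\cO\), uniformizer \(\varpi\) and residue field \(\FF\). We enlarge \(E\) when needed. Fix an absolutely irreducible \(\bar\rho:G_{\Qp}\to\GL_2(\FF)\) with determinant \(\bar\varepsilon\), and let \(\pi\) be the corresponding supersingular representation of \(G\). Fix a character \(\bar\chi:T\to\FF^\times\).

The group \(T\) is the product of a finite group of order prime to \(p\) and a group \(T_1\simeq\ZZ_p\). Fix a generator \(t_0\) of \(T_1\), and let \(\mu:T\to\FF_p\) be the homomorphism with \(\mu(t_0)=1\). Let \(\rec:G_L\to T\) be the reciprocity map. For a character \(\chi\) of \(T\), we now write \(\chi_L=\chi\circ\rec\).

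\subsection{The universal family}\label{subsec:family}

Let \(R\simeq\cO[\![x_1,x_2,x_3]\!]\) be the universal deformation ring of \(\bar\rho\) with determinant \(\varepsilon\). Set \(\cR=R[\![T_1]\!]\). Unless a specialization is indicated, \(V\) and \(\chi\) are the universal lifts of \(\bar\rho\) and \(\bar\chi\) over \(\cR\), and tensor products are over \(\cR\). The letter \(Q\) denotes an \(\cR\)-module of finite length. We evaluate functors of \(Q\) on a complete local \(\cR\)-algebra \(\Lambda\) by taking the limit over its Artinian quotients.

Call a locally finite smooth \(\cO\)-torsion representation of \(G\) \emph{\(\pi\)-primary} if all its irreducible subquotients are isomorphic to \(\pi\). Let \(J\) be an injective envelope of \(\pi\) in this category. By \cite[\S6]{Pas13}, \(\End_G(J)\simeq R\), and \(\Hom_G(-,J)\) is an anti-equivalence onto compact \(R\)-modules. Let \(\Pi(Q)\) correspond to the Pontryagin dual of \(Q\). This functor is exact, \(\Pi(\FF)=\pi\), and \(\Pi(\Lambda)\) is the representation denoted \(\Pi(V\otimes\Lambda)\) in the introduction.

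\begin{lemma}\label{lem:free}
There are free \(\cR\)-modules \(A\) and \(H\), of ranks \(2\) and \(4\), with natural isomorphisms
\[
 (\Pi(Q)\otimes\chi^{-1})^T=A\otimes Q,\qquad
 H^1(L,V\otimes\chi_L\otimes Q)=H\otimes Q.
\]
In both cases the cohomology vanishes in all other degrees.
\end{lemma}
\begin{proof}
By d\'evissage it is enough to check the vanishing and the dimensions for \(Q=\FF\), since both functors are then exact. For \(T\), this is \cite[Theorem A(i)]{CW}. If \(\bar\rho|_{G_L}\) contained \(\bar\chi_L^{\pm1}\), then \(\bar\rho\) would be induced from it. Its determinant would be the quadratic character of \(L/\Qp\), which is not \(\bar\varepsilon\) because \(p\ge5\). Thus \(H^0=H^2=0\), and the Euler characteristic formula gives \(\dim H^1=4\).
\end{proof}

\subsection{The restriction map}\label{subsec:c}

Let \(Y\) be the Severi--Brauer conic of \(D\), viewed as an adic space over \(\Qp\). The Lubin--Tate tower modulo the center, with its descent datum, is a \(G'\)-equivariant \(G\)-torsor \(\mathcal M\to Y\). It attaches to a smooth torsion representation \(W\) of \(G\) an equivariant \'etale sheaf \(\cF_W\), exactly and compatibly with tensor products. Put \(\cS^i(W)=H^i(Y_{\mathbb C_p},\cF_W)\). Then \(\cS^i=0\) for \(i>2\), and \(\cS^0(W)=0\) if \(W\) has no \(\SL_2(\Qp)\)-invariants \cite[Theorem 3.2, Proposition 4.7]{Scholze}. In particular, \(\cS^1\) is left exact on \(\pi\)-primary representations.

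We use the \'etale cohomology of quotients by \(T\) and its Hochschild--Serre spectral sequences; see \cite[\S2]{Scholze}. Write \(\cF_Q=\cF_{\Pi(Q)}\otimes\chi^{-1}\), where the twist modifies only the action of \(T\). Since \(\cS^0\) vanishes, we have
\[
 B(Q):=\bigl(\cS^1(\Pi(Q))\otimes\chi^{-1}\otimes V\bigr)^{G_{\Qp}\times T}
 =H^1([Y/T],\cF_Q\otimes V).
\]
The functor \(B\) is left exact, and \(B(\Lambda)=\JL(V\otimes\Lambda)^\chi\).

The torus \(T\) has two fixed points on \(Y\). They are defined over \(L\) and conjugate over \(\Qp\), and \(t\in T\) acts on their tangent lines by \((t/\bar t)^{\pm1}\). By Lubin--Tate theory, \(G_L\times T\) acts on the stalk \(W\) of \(\cF_W\) at such a point through
\begin{equation}\label{eq:stalk}
 (\sigma,t)\longmapsto\iota\bigl(\rec(\sigma)^{\pm1}t\bigr),
\end{equation}
where \(\iota:T\to G\) comes from an embedding \(L\to M_2(\Qp)\). An element \(j\in G'\) that normalizes and inverts \(T\) exchanges the two points, so each sign occurs once. Let \(x\) be the point with sign \(+\), and identify \(T\) with \(\iota(T)\).

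By \eqref{eq:stalk} and Lemma~\ref{lem:free}, the \(T\)-cohomology of the stalk of \(\cF_Q\) at \(x\) is the Galois module \(A\otimes Q\otimes\chi_L\), placed in degree zero. Restriction to \(x\) is therefore a natural map
\[
 c:B(Q)\longrightarrow A\otimes H\otimes Q.
\]
For \(\theta\in A^*\), we write \(c(\theta\otimes b)\in H\otimes Q\) for the contraction of \(c(b)\) with \(\theta\). This is the map of Theorem~\ref{thm:main}.

\subsection{A pairing on eigenvectors}

Although \(\pi\otimes\pi\) has no invariant linear form, it has one in cohomological degree one. Given \(e\in\operatorname{Ext}^1_G(\pi\otimes\pi,\FF)\) and a \(T\)-invariant vector \(v\in\pi\otimes\pi\), write \(e(v)\in H^1(T,\FF)=\FF\mu\) for its image under the connecting map.

\begin{lemma}\label{lem:e}
There is a class \(e\) such that \((a,a')\mapsto e(a\otimes a')\) is a perfect pairing between \(\pi^{\bar\chi}\) and \(\pi^{\bar\chi^{-1}}\).
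\end{lemma}
\begin{proof}
Let \(\mathbf D\) be the \((\varphi,\Gamma)\)-module of \(\bar\rho\) over \(\FF(\!(X)\!)\). By \cite[Th\'eor\`eme II.3.1]{Colmez}, there is an exact sequence of continuous representations of \(G\)
\[
 0\longrightarrow\pi^\vee\longrightarrow\mathbf D\boxtimes\mathbb P^1\longrightarrow\pi\longrightarrow0.
\]
A linear section gives a continuous cocycle with values in \(\Hom(\pi,\pi^\vee)=(\pi\otimes\pi)^\vee\), hence a smooth extension \(e\). The resulting pairing on \(\pi^{T_1}\) is given by the \(T\)-equivariant connecting map \(\pi^{T_1}\to(\pi^\vee)_{T_1}=(\pi^{T_1})^*\). It therefore suffices to show that any \(v\in\mathbf D\boxtimes\mathbb P^1\) fixed by \(T_1\) is zero.

After conjugation, \(L\) is generated by \(\alpha=\smat01\delta0\), where \(\delta\) is a nonsquare unit or a uniformizer. For \(i\in\ZZ_p\) and \(n\ge1\), put \(\beta=\smat{p^n}i01\) and \(u=(1-\delta i^2)^{-1}\in\ZZ_p^\times\). Set \(v_0=\Res_{\ZZ_p}v\) and
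\[
 v_{n,i}=\Res_{\ZZ_p}(\beta^{-1}v)=\psi^n\bigl((1+X)^{-i}v_0\bigr).
\]
These vectors lie in a fixed \(\psi\)-stable lattice of \(\mathbf D\), which is compact. The matrix
\[
 \beta^{-1}(1+p^nu\alpha)\beta=
 \begin{pmatrix}1-p^n\delta iu&1\\p^{2n}\delta u&1+p^n\delta iu\end{pmatrix}
\]
fixes \(\beta^{-1}v\) and preserves \(\ZZ_p\), so it fixes \(v_{n,i}\). It tends, uniformly in \(i\), to \(\smat1101\), which acts as \(1+X\). By continuity and compactness, \(Xv_{n,i}\to0\) uniformly in \(i\). Hence \(v_{n,i}\to0\) uniformly in \(i\). Now
\[
 v_0=\sum_{i=0}^{p^n-1}(1+X)^i\varphi^n(v_{n,i}),
\]
and \(\mathbf D\) has arbitrarily small \(\varphi\)-stable lattices. Thus \(v_0=0\). The same argument applies to \(\alpha v\). As \(\ZZ_p\) and \(\alpha\ZZ_p\) cover \(\mathbb P^1(\Qp)\), we get \(v=0\).
\end{proof}

\subsection{The self-intersection of the CM point}\label{subsec:gysin}

Let \(\cY=[Y_L/T]\). Kummer theory for the equivariant line bundle \(\cO(x)\) and its canonical section gives a class \([x]\in H^2_x(\cY,\mu_{p^n})\) with support in \(x\). Let \(\mathcal E\) be an \'etale sheaf on \(\cY\) killed by \(p^n\). The point \(x\) is the limit of the \(T\)-stable closed discs around it, so every class in \(H^i(G_L\times T,\mathcal E_x)\) extends to one of these discs, uniquely after shrinking. Cup product with \([x]\) and excision define
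\[
 x_!:H^i(G_L\times T,\mathcal E_x)\longrightarrow H^{i+2}(\cY,\mathcal E(1)).
\]
By construction,
\begin{equation}\label{eq:projection}
 x_!(\alpha)\cup\beta=x_!(\alpha\cup x^*\beta),\qquad x^*x_!(\alpha)=\alpha\cup c_1,
\end{equation}
where \(c_1\in H^2(G_L\times T,\mu_{p^n})\) is the Chern class of the tangent line at \(x\). Since \([x]\) has degree one on \(Y_{\mathbb C_p}=\mathbb P^1\), the map
\[
 x_!:H^2(L,\FF(1))\otimes H^1(T,\FF)\longrightarrow H^5(\cY,\FF(2))
\]
is an isomorphism. Together with \(\inv_L\) and \(\mu\), it gives \(\tr:H^5(\cY,\FF(2))\simeq\FF\).

Put \(N(Q)=H^2(\cY,\cF_Q\otimes\chi_L^{-1}(1))\). Using \(\inv_L\), we obtain natural maps
\[
 A\otimes Q\xrightarrow{\ x_!\ }N(Q)\xrightarrow{\ x^*\ }A\otimes Q.
\]
The automorphism \(w=(j,\tau)\) of \(\cY\) fixes \(x\). It carries each construction for \(\chi\) to the same construction for \(\chi^{-1}\). Take \(Q=\FF\), and define
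\[
 e(a\otimes wa')=[a,a']\mu,\qquad P(n,n')=\tr e(n\cup wn')
\]
for \(a,a'\in A\otimes\FF\) and \(n,n'\in N(\FF)\). In the second formula, \(e\) is viewed as a morphism \(\cF_{\pi\otimes\pi}\to\FF[1]\). The pairing \([\ ,\ ]\) is perfect by Lemma~\ref{lem:e}.

\begin{proposition}\label{prop:self}
With signs independent of the arguments, we have
\[
 P(x_!a,n)=\pm[a,x^*n],\qquad P(x_!a,x_!a')=\pm2[a,a'].
\]
\end{proposition}
\begin{proof}
Put \(\mu_L=\mu\circ\rec\). By \eqref{eq:stalk}, applying \(e\) to the section \(a\otimes wa'\) at \(x\) gives
\[
 [a,a'](\mu_L+\mu)\in H^1(G_L\times T,\FF).
\]
The class \(\mu_L\) has zero product with \(H^2(L,\FF(1))\). The first formula therefore follows from \eqref{eq:projection}.

For the second, we must compute \((\mu_L+\mu)\cup c_1\), and we may restrict to \(G_L\times T_1\). The element \(t_0\) acts on the tangent line by the principal unit \(u=(t_0/\bar t_0)^{\pm1}\). Choose a \(p\)-th root \(u^{1/p}\), and lift the cocycle \((\sigma,t_0^k)\mapsto u^k\) to the cochain \((\sigma,t_0^k)\mapsto(u^{1/p})^k\). Taking its coboundary gives \(c_1=\pm\kappa(u)\cup\mu\), where \(\kappa(u)\in H^1(L,\mu_p)\) is the Kummer class. Since \(\mu\cup\mu=0\), the number to be computed is
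\[
 \pm\inv_L(\mu_L\cup\kappa(u))=\pm\mu(u).
\]
The image of \(u\) in \(T\) is \(t_0^{\pm2}\), so this number is \(\pm2\).
\end{proof}

\section{Heegner classes and toric periods}\label{sec:global}

\subsection{Completed cohomology}\label{subsec:completed}

Fix \(\overline\QQ\subset\overline\QQ_p\). Let \(\bar r:G_\QQ\to\GL_2(\FF)\) have determinant \(\bar\varepsilon\) and restrict to \(\bar\rho\) at \(p\). Let \(\fm\) be the corresponding maximal ideal of the Hecke algebra. It is not Eisenstein.

For a prime \(\ell\ne p\), let \(\mathbb D\) and \(\mathbb B\) be the quaternion algebras over \(\QQ\) ramified at \(\{\ell,\infty\}\) and \(\{p,\ell\}\). We identify them at the finite places other than \(p\). Put \(S=\mathbb D^\times\backslash(\mathbb D\otimes\Af)^\times/\Af^\times\). Let \(U^p\) be a tame level which is \emph{small}, meaning torsion-free at one place. Let \(X=\varprojlim_{U_p}X_{U_pU^p}\) be the tower of Shimura curves over \(\QQ\) for the adjoint group of \(\mathbb B^\times\), and let \(\widetilde H^i\) be its geometric completed cohomology. We use the following results.

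\begin{itemize}
\item[(a)] The representation \(C(S/U^p,E/\cO)_\fm\) is \(\pi\)-primary. For a newform \(f\) lifting \(\bar r\), the \(f\)-eigenspace of \(C(S/U^p,E)\) is a finite direct sum of copies of \(\Pi(r_f|_{G_{\Qp}})[1/p]\). See \cite[Th\'eor\`eme 5.4]{DLB} and \cite[\S5]{Pas22}, which follow Emerton.
\item[(b)] Uniformization identifies \(X\) over \(\Qp\) with \((\mathcal M\times S/U^p)/G\). The derived direct image of \(\cO/\varpi^n\) under the projection \(X\to Y\) is \(\cF_{C(S/U^p,\cO/\varpi^n)}\). Hence \(\cS^i(C(S/U^p,\cO/\varpi^n))=\widetilde H^i(\cO/\varpi^n)\), equivariantly for \(G_{\Qp}\times G'\) and the Hecke operators \cite[\S6]{Scholze}.
\end{itemize}

We treat two cases together. Either \(\Lambda=\FF\) and \(r=\bar r\), or \(\Lambda=\cO\) and \(r=r_f\), where \(f\) has weight two and trivial character and lifts \(\bar r\). Specialize \(V\) to \(r|_{G_{\Qp}}\), and \(\chi\) to a character of finite order. Suppose given a \(G\)-map
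\[
 i:\Pi(\Lambda)\longrightarrow C(S/U^p,\Lambda)
\]
that is injective modulo \(\varpi\) and has image in the Hecke eigenspace of \(r\). If \(f\) is discrete series at \(\ell\), such an \(i\) exists for some \(U^p\), by (a) and the Jacquet--Langlands correspondence.

By left exactness, \(i\) embeds \(\cS^1(\Pi(\Lambda))\) in the \(r\)-eigenspace of \(\widetilde H^1(\Lambda)\). This eigenspace is \(r^*\)-isotypic, by the Eichler--Shimura relation \cite[\S5]{Scholze}. Consequently,
\begin{equation}\label{eq:typic}
 \cS^1(\Pi(\Lambda))\text{ is }V^*\text{-isotypic}.
\end{equation}
Moreover, \(V\) has only scalar endomorphisms, so every \(b\in B(\Lambda)\) gives a \(G_\QQ\)-invariant element of \(\widetilde H^1\otimes r\). Since \(\widetilde H^0\) is Eisenstein, this element comes from a unique class
\[
 i(b)\in H^1([X/T],r\otimes\chi^{-1})_\fm.
\]

\subsection{The localization formula}\label{subsec:heegner}

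Let \(K\) be an imaginary quadratic field with \(K_p=L\) in which \(\ell\) does not split. Put \(\bT=\Res_{K/\QQ}\mathbb G_m/\mathbb G_m\), and embed \(K\) in \(\mathbb B\) compatibly with \(L\subset D\). Each of the two fixed points of \(K^\times\) in \(\mathbb C\smallsetminus\mathbb R\) defines a CM point of the full tower. Its \(\bT(\Af)\)-orbit gives a map to \(X\) from the profinite group
\[
 \cG=\bT(\QQ)\backslash\bT(\Af)/(U^p\cap\bT(\Af)),
\]
which contains \(T\) as an open subgroup. By Shimura reciprocity, \(G_K\) acts on functions on \(\cG\) through the reciprocity map for one of these points, and through its inverse for the other. Let \(P_0\) be the first.

The point \(P_0\) is fixed by \(\bT(\QQ)\), and the projection to \(Y\) is invariant under the adelic action away from \(p\). Hence \(P_0\) lies over a fixed point of \(T\), which is \(x\) by our choice of signs. The corresponding point of the fiber \(S\) is again fixed by \(\bT(\QQ)\). After conjugating the identifications, we may therefore assume that it is the class of \(1\), and that \(\bT(\Af)\) acts through an embedding \(K\to\mathbb D\). Thus \(\cG\to X\) factors through the fiber over \(x\), by the natural map \(\cG\to S/U^p\).

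Let \(\xi\) be a character of \(\cG\) extending \(\chi\), and enlarge \(\Lambda\) to contain its values. For a \(\chi\)-eigenfunction \(\phi\) on \(\cG\) or on \(S/U^p\), put
\begin{equation}\label{eq:period}
 \theta_\xi(\phi)=\sum_{t\in\cG/T}\xi(t)^{-1}\phi(t).
\end{equation}
We also write \(\theta_\xi\) for the linear form \(\theta_\xi\circ i\) on \(A\otimes\Lambda\). As \(T\) acts freely on \(\cG\), the pullback of \(i(b)\) to \(\cG\) is a class in \(H^1(K,r\otimes C(\cG,\Lambda)^\chi)\). Applying \eqref{eq:period} gives
\[
 z_\xi(b)\in H^1(K,r\otimes\xi).
\]
Shrinking \(U^p\) multiplies \(\theta_\xi\) and \(z_\xi\) by the same index.

The class \(z_\xi(b)\) is unramified at each \(v\nmid p\ell\) where \(U_v\) is hyperspecial and contains the image of \(\cO_{K,v}^\times\). Indeed, the residues of \(i(b)\) along the special fiber at \(v\) lie in an Eisenstein module. They therefore vanish, and \(i(b)\) extends to the smooth proper model.

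\begin{proposition}\label{prop:loc}
For \(b\in B(\Lambda)\), we have \(\loc_pz_\xi(b)=c(\theta_\xi\otimes b)\).
\end{proposition}
\begin{proof}
By (b), the restriction of \(i(b)\) to the fiber over \(x\) is the image of \(c(b)\) under \(i\) in \(H^1(L,V\otimes C(S/U^p,\Lambda)^\chi)\). Pull it back to \(\cG\) and apply \eqref{eq:period}.
\end{proof}

\begin{lemma}\label{lem:reciprocity}
The image of \(H^1(K,r_f\otimes\xi)[1/p]\) in \(H\otimes E\) is totally isotropic.
\end{lemma}
\begin{proof}
For \(v\nmid p\), local-global compatibility and purity give \(H^0(K_v,r_f\otimes\xi^{\pm1})=0\). Hence \(H^1(K_v,r_f\otimes\xi)[1/p]=0\), by duality and the Euler characteristic formula. For global classes \(z,z'\), the local invariants of \(z\cup z'^{\,\tau}\) sum to zero, and \(K\) has only one place above \(p\).
\end{proof}

\subsection{Nonvanishing of periods}\label{subsec:nonvanishing}

In this subsection, \(S\) may be attached to any definite quaternion algebra over \(\QQ\) containing \(K\). We assume that
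\begin{equation}\label{eq:K}
 K\text{ is ramified at a prime where }r\text{ is unramified}.
\end{equation}
Let \(q\ne p\) be an odd prime that is inert in \(K\) and at which the algebra is split. Choose coordinates at \(q\) in which \(K_q\) is generated by \(\sqrt d=\smat01d0\), with \(d\in\ZZ_q^\times\). Put \(g_n=\diag(q^n,1)\). Let \(T^c=T\times T^{c,p}\) be the maximal compact subgroup of \(\bT(\Af^q)\). If \(\Lambda=\FF\), assume that \([T^{c,p}:T^{c,p}\cap U^p]\) is prime to \(p\). Periods of translates by \(g_n\) are formed with the level \(g_nU^pg_n^{-1}\).

\begin{lemma}\label{lem:vatsal}
Let \(\phi_1,\dots,\phi_s\in C(S/U^p,\Lambda)\) be nonzero functions, where \(U_q=\PGL_2(\ZZ_q)\). Suppose that they have the Hecke eigenvalues of \(r\) at almost all primes, and that \(T^c\) acts on all of them by the same character \(\chi_c\) of finite order. Then, for every large \(n\), there is a character \(\xi\) of finite order extending \(\chi_c\), of conductor \(q^n\) at \(q\), such that
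\[
 \theta_\xi(g_n\phi_k)\ne0\qquad(1\le k\le s).
\]
At any fixed prime split in \(K\), the value of \(\xi\) on a uniformizer has order tending to infinity with \(n\).
\end{lemma}
\begin{proof}
The image of \(\bT(\QQ_q)\) is open in the compact group \(\bT(\QQ)\backslash\bT(\Af)/\ker\chi_c\). This group is therefore \(\Delta\times\Gamma\), with \(\Delta\) finite and \(\Gamma\simeq\ZZ_q\). An element of \(\bT(\QQ)\) with trivial \(q\)-component is trivial. Hence \(\Delta_0=T^c/\ker\chi_c\) embeds in \(\Delta\), and an element of \(\bT(\Af^q)\) maps into \(\Delta\) only if it lies in \(T^c\). In particular, representatives \(\delta\) of \(\Delta/\Delta_0\) are distinct modulo \(\bT(\QQ)\bT(\Af^q)\).

Extend \(\chi_c\) to a character \(\xi_0\) of \(\Delta\). Enlarge \(\Lambda\) to contain its values and \(\mu_q\), and let \(q^m\) be the order of \(\mu_{q^\infty}(\Lambda)\). For large \(n\), the image \(\Gamma_n\) of \(1+q^n\ZZ_q\sqrt d\) lies in \(\Gamma\). Let \(\nu\) be a faithful character of \(\Gamma/\Gamma_n\), and put \(\xi=\xi_0\nu\). A uniformizer at a split prime has nonzero component in \(\Gamma\), which proves the last assertion.

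Let \(\phi\) be one of the \(\phi_k\), and suppose that \(\theta_\xi(g_n\phi)=0\). Then
\[
 \sum_\delta\sum_{\gamma\in\Gamma/\Gamma_n}\xi(\delta\gamma)^{-1}\phi(\delta\gamma tg_n)=0
 \qquad(t\in\bT(\Af)).
\]
Take the trace from \(\Lambda[\nu]\) to \(\Lambda\). The degree is a power of \(q\), and a root of unity of \(q\)-power order outside \(\Lambda\) has trace zero. So only \(\gamma\in\Gamma_{n-m}/\Gamma_n\) contribute. Since
\[
 g_n^{-1}(1+q^{n-m}h\sqrt d)g_n\in\smat1{h/q^m}01\GL_2(\ZZ_q)\qquad(h\in\ZZ_q),
\]
there is a faithful character \(\psi\) of \(\ZZ/q^m\) such that, for all \(t\),
\begin{equation}\label{eq:relation}
 \sum_\delta\xi_0(\delta)^{-1}\phi^\psi(\delta tg_n)=0,
 \qquad\text{where }\phi^\psi=\sum_{h\bmod q^m}\psi(h)\smat1{h/q^m}01\phi.
\end{equation}

We claim that \(\phi^\psi\ne0\). Otherwise, translating by \(\diag(\ZZ_q^\times,1)\) gives the same vanishing for every faithful \(\psi\). Then \(\phi\) is fixed by \(\smat1{1/q}01\), and hence by \(\SL_2(\QQ_q)\). By strong approximation it factors through the reduced norm. This is impossible because \(\fm\) is not Eisenstein.

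Let \(\eta\) be the quadratic character of \(K\) composed with the reduced norm. Neither function \((1\pm\eta)\phi^\psi\) factors through the norm. Indeed, by \eqref{eq:K} there is a good prime \(v\), inert in \(K\), whose Hecke eigenvalue \(a_v\) is a unit. The operator \(T_v+a_v\) sends both functions to \(2a_v\phi^\psi\). Thus \(\phi^\psi\) is nonconstant on some fiber of the norm in each of the two sets \(\eta=\pm1\). This remains true modulo a fixed power of \(\varpi\), and the reduction of \(\phi^\psi\) has some finite level \(U\). These choices can be made for all \(\phi_k\) and \(\psi\) at once.

We now apply \cite[Corollary 2.10]{CV}. Because the \(\delta\) are distinct modulo \(\bT(\QQ)\bT(\Af^q)\), it says that for large \(n\) the set
\[
 \{(\delta tg_n)_\delta:t\in\bT(\Af)\}\subset(S/U)^{\Delta/\Delta_0}
\]
is a union of fibers of the coordinatewise norm map. The norms of the \(tg_n\) exhaust the classes with \(\eta=(-1)^n\). We can therefore change the value of one term of \eqref{eq:relation} while fixing all the others. This is a contradiction.
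\end{proof}

\subsection{Isotropy}\label{subsec:isotropy}

For the rest of this section and in \S\ref{sec:proof}, we use the following \(\bar r\).

\begin{lemma}\label{lem:globalize}
There is a modular \(\bar r\) as in \S\ref{subsec:completed} with these properties.
\begin{enumerate}
\item Its image has order prime to \(p\) and contains \(\diag(1,\lambda)\) for every \(\lambda\in\FF_p^\times\).
\item Outside \(p\), it is ramified exactly at two odd primes \(m,\ell_0\not\equiv\pm1\pmod p\), and it is irreducible at \(\ell_0\).
\item The points \(r_f|_{G_{\Qp}}\), for newforms \(f\) of weight two and trivial character lifting \(\bar r\), are Zariski dense in \(\Spec R\).
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a prime \(m>p^2\) with \(m\equiv3\pmod4\) and \(m\not\equiv\pm1\pmod p\), such that \(p\) is inert in \(M=\QQ(\sqrt{-m})\). Choose a prime \(\ell_0\ne p\) inert in \(M\), with \(\ell_0\equiv-1\pmod{p^2-1}\) and \(\ell_0\not\equiv\pm1\pmod p\). Let \(\psi_0\) be the mod \(p\) reduction of a canonical Hecke character of \(M\) of conductor \(\sqrt{-m}\), so that \(\det\Ind\psi_0=\bar\varepsilon\).

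The representation \(\bar\rho\) is induced from a character of \(M_p^\times\). Comparing determinants shows that this character differs from \(\psi_{0,p}\) by a character of \(M_p^\times/\Qp^\times\). As \(\cO_M^\times=\{\pm1\}\), there is a ring class character \(\psi_1\) with this component at \(p\), of order \(p^2-1\) on inertia at \(\ell_0\), and unramified elsewhere. Put \(\bar r=\Ind_M^\QQ\psi_0\psi_1\). Inertia at \(\ell_0\) gives all matrices \(\diag(u,u^{-1})\) with \(u\in\FF_{p^2}^\times\). Inertia at \(p\) gives diagonal matrices over \(\FF_{p^2}\) of every determinant in \(\FF_p^\times\). This proves (1) and (2), and shows that \(\bar r|_{G_{\QQ(\zeta_p)}}\) is absolutely irreducible.

Let \(R_p\) be the deformation ring of \(\bar\rho\) with no condition on the determinant. Twisting by a square root of \(\varepsilon\cdot\det^{-1}\) defines an injection \(R\to R_p\). The construction of \cite[\S7]{CEGGPS} applies to \(\bar r\). It patches the homology of modular curves, localized at \(\fm\), into a module \(M_\infty\), and \(R_p\) acts faithfully on \(M_\infty\) by the main theorem of that paper.

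Suppose that \(s\in R\) vanishes at the points in (3). A newform of weight two lifting \(\bar r\) has nebentypus of \(p\)-power order, so it has a twist with trivial character that still lifts \(\bar r\). Hence the image of \(s\) in \(R_p\) vanishes at all these newforms. The localized homology groups at finite level are torsion-free, and the Hecke algebras generated by the good primes are reduced. So \(s\) kills these groups, and hence kills \(M_\infty\). Thus \(s=0\).
\end{proof}

\begin{proposition}\label{prop:isotropy}
For \(\theta\in A^*\) and \(b\in B(\cR)\), we have \(\langle c(\theta\otimes b),c(\theta\otimes b)\rangle=0\).
\end{proposition}
\begin{proof}
The pairs \((r_f|_{G_{\Qp}},\chi)\), with \(f\) as in Lemma~\ref{lem:globalize}(3) and \(\chi\) of finite order, are Zariski dense in the reduced scheme \(\Spec\cR\). Specialize to such a pair. The form \(f\) is supercuspidal at \(\ell=\ell_0\). Choose \(K\) as in \S\ref{subsec:heegner} satisfying \eqref{eq:K}, then an embedding \(i\), and then a large prime \(q\) inert in \(K\). After projecting and rescaling, we may assume that \(T^{c,p}\) acts on the image of \(i\) by a character.

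Suppose that the binary quadratic form \(\theta\mapsto\langle c(\theta\otimes b),c(\theta\otimes b)\rangle\) is nonzero. After enlarging \(E\), it equals \(\theta(a_1)\theta(a_2)\) with nonzero \(a_1,a_2\in A\otimes E\). By Proposition~\ref{prop:loc} and Lemma~\ref{lem:reciprocity}, applied to the embedding \(g_ni\), it vanishes at \(\theta_\xi\circ g_ni\) for every \(n\) and \(\xi\). This contradicts Lemma~\ref{lem:vatsal} for integral multiples of \(i(a_1)\) and \(i(a_2)\).
\end{proof}

\subsection{Injectivity}\label{subsec:injectivity}

\begin{proposition}\label{prop:injective}
The map \(c:B(Q)\to A\otimes H\otimes Q\) is injective.
\end{proposition}
\begin{proof}
By left exactness we may take \(Q=\FF\). Suppose that \(b\ne0\) and \(c(b)=0\). Let \(U_p\) be an open normal subgroup of \(G'\) fixing \(b\). We shall construct two global classes whose local pairings vanish at all places but one.

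\emph{The character.} The representation \(\bar r\) comes from a form of weight two on \(\Gamma_0(N_0p^a)\), for some \(a\) and some \(N_0\) prime to \(p\). Choose \(K\) with \(K_p=L\), satisfying \eqref{eq:K}, in which all primes dividing \(N_0\) split. Embed \(K\) in the quaternion algebra \(\mathbb D'\) ramified at \(\{p,\infty\}\), and let \(S'\) be the analogue of \(S\) for \(\mathbb D'\). Let \(U^p\) be the tame level of an Eichler order of level \(N_0\) containing \(\cO_K\). When a small level is needed, we shrink \(U^p\) at the prime \(m\mid N_0\). As \(m\not\equiv1\pmod p\), this changes \(\theta_\xi\) and \(z_\xi\) by a unit.

Let \(\Phi\) be the finite set of nonzero \(\bar\chi\)-eigenfunctions \(S'/U_pU^p\to\FF\) with the Hecke eigenvalues of \(\bar r\) at almost all primes. Choose a large inert prime \(q\). The group \(T^{c,p}/(T^{c,p}\cap U^p)\) is an elementary \(2\)-group, generated by uniformizers \(\varpi_v\) at the primes \(v\ne p\) ramified in \(K\). The operator \(1+\varpi_v\) kills no nonzero Hecke eigenfunction for \(\bar r\) that is spherical at \(v\), because such a function would be invariant under \(\SL_2(\QQ_v)\). So the \(T^{c,p}\)-average of each \(\phi\in\Phi\) is nonzero.

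Lemma~\ref{lem:vatsal}, applied to these averages, gives \(n\) and a character \(\xi\), unramified outside \(pq\), such that
\begin{equation}\label{eq:Phi}
 \theta_\xi(g_n\phi)\ne0\qquad(\phi\in\Phi).
\end{equation}
Taking \(n\) large, we may assume that \(\xi^2\) is ramified at \(q\) and that \(H^0(K_v,\bar r\otimes\xi^{\pm1})=0\) for \(v\mid N_0q\). Then \(H^1(K_v,\bar r\otimes\xi)=0\) for these \(v\).

\emph{The auxiliary prime.} By the global Euler characteristic formula, there is a nonzero class \(y\in H^1(K,\bar r\otimes\xi^{-1})\) unramified outside \(N_0pq\). View it as a cocycle of \(G_\QQ\) with values in \(W=\bar r\otimes\Ind\xi^{-1}\). This representation is irreducible, by \eqref{eq:K} and the ramification of \(\xi^2\) at \(q\). Let \(K_1\) be the field cut out by \(\bar r\) and \(\xi\) over \(K\). Its degree is prime to \(p\), so \(y(G_{K_1})\) spans \(W\).

By Lemma~\ref{lem:globalize}(1) and \eqref{eq:K}, there is \(g\in G_\QQ\smallsetminus G_K\) with \(\bar r(g)=\diag(1,\lambda)\) and \(\lambda\ne\pm1\). The eigenvalues of \(g\) on \(\Ind\xi^{-1}\) are \(\pm1\), so \((g-1)W\ne W\). Since \(y(hg)=y(h)+y(g)\) for \(h\in G_{K_1}\), we can choose \(h\) with \(y(hg)\notin(g-1)W\). The Chebotarev density theorem now gives a prime \(\ell\nmid N_0pq\), inert in \(K\), such that
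\[
 \ell\not\equiv\pm1\pmod p,\qquad \bar r|_{G_{\QQ_\ell}}=\FF\oplus\FF(1),\qquad \loc_\ell y\ne0.
\]
The character \(\xi\) is trivial on \(G_{K_\ell}\). As \(\ell^2\not\equiv1\pmod p\), the unramified class \(\loc_\ell y\) comes from the summand \(\FF\).

\emph{The residue function.} Use this \(\ell\) in \S\ref{subsec:completed}. Identify \(\mathbb B\) with \(\mathbb D'\) at the finite places other than \(\ell\), compatibly with \(K\). Keep the level there, and take \(U_\ell=\mathbb B_\ell^\times/\QQ_\ell^\times\). By Ribet's level raising theorem \cite{Ribet} and the Jacquet--Langlands correspondence, \(C(S/U^p,\FF)[\fm]\ne0\). By (a), this space contains \(\pi\). We obtain an embedding \(i\), and \(i(b)\) gives a class in \(H^1(X_{U_pU^p},\bar r)\). Its geometric restriction is an injection \(\bar r^*\to H^1(X_{U_pU^p,\overline\QQ},\FF)\).

By the \v Cerednik--Drinfeld theorem at \(\ell\) \cite{BC}, this curve has a regular semistable model over \(\ZZ_\ell\). The components of the special fiber are rational curves, indexed Hecke-equivariantly by the points of \(S'\) at the corresponding level. Frobenius acts trivially on the dual graph.

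Let \(b_1\) be the \(\FF(1)\)-component of \(i(b)\) over \(\QQ_\ell\). Its residues along the components define a function \(\phi:S'/U_pU^p\to\FF\). If \(\phi=0\), then \(b_1\) extends to the model by purity. Its geometric restriction then comes from a Frobenius-invariant element of \(H^1(\text{dual graph},\FF)(1)\), and so vanishes because \(\ell\not\equiv1\pmod p\). This contradicts the injectivity just noted. Hence \(\phi\in\Phi\).

\emph{Reciprocity.} Form \(z=z_\xi(b)\) using the embedding \(g_ni\). The points \(P_0t\) are rational over the unramified field \(K_\ell\), so they reduce to smooth points of the special fiber. Since \(P_0\) is fixed by \(\bT(\QQ)\), the Skolem--Noether theorem shows that \(P_0t\) reduces to the component indexed by \(t_1t\in S'\), for a fixed \(t_1\in\bT(\Af)\). At such a point, the pullback of a \(\mu_p\)-torsor is a class in \(K_\ell^\times/(K_\ell^\times)^p\) whose valuation is the residue along that component. The \(\FF(1)\)-component of \(\loc_\ell z\) therefore has valuation \(\theta_\xi(g_n\phi)\), up to a unit. By \eqref{eq:Phi},
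\[
 \inv_\ell(z\cup y)\ne0.
\]
On the other hand, \(\loc_pz=0\) by Proposition~\ref{prop:loc}. The local cohomology vanishes at \(v\mid N_0q\), and both classes are unramified at all remaining places. This contradicts global reciprocity.
\end{proof}

\section{The structure of the Galois cohomology}\label{sec:proof}

We first show that Scholze's functor behaves well in our family. For generic \(\pi\), the vanishing of \(\cS^2(\pi)\) is due to Hu--Wang \cite[Theorem 1.2]{HW}. We follow their use of flatness, with Proposition~\ref{prop:injective} supplying the dimension bound.

\begin{lemma}\label{lem:exact}
We have \(\cS^2(\pi)=0\). For every \(Q\), the natural map
\[
 V^*\otimes\Hom_{\cR[G_{\Qp}]}\bigl(V^*,\cS^1(\Pi(Q))\bigr)\longrightarrow\cS^1(\Pi(Q))
\]
is an isomorphism.
\end{lemma}
\begin{proof}
Take \(\ell=\ell_0\), and choose \(U^p\) such that \(C=C(S/U^p,E/\cO)_\fm\) is nonzero. By \eqref{eq:typic}, \(\cS^1(\pi)\) is \(\bar\rho^*\)-isotypic. Lemma~\ref{lem:free} and Proposition~\ref{prop:injective}, applied to all \(\bar\chi\), show that \(\pi\) and \(\cS^1(\pi)\) have finite-dimensional \(T_1\)-invariants. Their duals are thus finitely generated over \(\FF[\![T_1]\!]\). In particular, both have Gelfand--Kirillov dimension at most one.

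Since \(C\) is admissible, the \(R\)-module \(M=\Hom_G(C,J)\) is finitely generated. Write \(\pi=\ind_{G_0}^G\sigma/(\mathsf T)\), where \(G_0=\PGL_2(\ZZ_p)\) and \(\mathsf T\) is the Hecke operator. The finitely generated \(R/\varpi\)-module \(M_\sigma=\Hom_{G_0}(\sigma,J)^\vee\) has infinite length, because \(\ind_{G_0}^G\sigma/(\mathsf T^n)\) is \(\pi\)-primary of length \(n\). However, \(M_\sigma\otimes_RM=\Hom_{G_0}(\sigma,C)^\vee\) is finite. So \(M/\varpi\) is not supported on all of \(\Spec R/\varpi\), and it has dimension at most two.

Choose \(s_1,s_2\) in the maximal ideal of \(R\) with \(M/(\varpi,s_1,s_2)\) finite. Then \(W=C[\varpi,s_1,s_2]\) is nonzero of finite length, and \(\cS^1(W)=\cS^1(C)[\varpi,s_1,s_2]\). Both have Gelfand--Kirillov dimension at most one.

The duals of \(C\) and of \(\cS^1(C)=\widetilde H^1(E/\cO)_\fm\) are finite free over the Iwasawa algebras of small open pro-\(p\) subgroups of \(G\) and \(G'\). For the second module, this is because the localized cohomology of the curves is concentrated in degree one, which also gives \(\cS^2(C)=0\). Both groups have dimension three. We apply the miracle flatness criterion \cite[Corollary A.29, Proposition A.30]{GN}: such a module is flat over a two-variable power series ring over \(\cO\) acting on it, provided that its closed fiber has codimension at least two.

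It follows that the Koszul complexes of \((\varpi,s_1,s_2)\) on \(C\) and on \(\cS^1(C)\) are exact in positive degrees. The first resolves \(W\), so \(\cS^2(W)\) is the first cohomology group of the second. Thus \(\cS^2(W)=0\). As \(\cS^2\) is right exact and \(\pi\) is a quotient of \(W\), we get \(\cS^2(\pi)=0\).

The functor \(Q\mapsto\cS^1(\Pi(Q))\) is now exact. It is therefore \(\Theta\otimes_RQ\), where \(\Theta\) is the completion of a free \(R\)-module. The map \(R[G_{\Qp}]\to\End_R(V^*)\) is surjective because \(\bar\rho\) is absolutely irreducible. By \eqref{eq:typic}, an element of its kernel acts on \(\Theta\) with matrix coefficients that vanish at the points of Lemma~\ref{lem:globalize}(3). It therefore acts as zero. The second assertion follows by Morita equivalence.
\end{proof}

\begin{lemma}\label{lem:N}
The map \(y\otimes b\mapsto y^\tau\cup b\) is a natural isomorphism \(H\otimes B(Q)\simeq N(Q)\), under which
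\[
 x^*(y\otimes b)=\pm\langle y,c(b)\rangle\in A\otimes Q.
\]
There is a bilinear form \(\beta\) on \(B(\FF)\) such that
\[
 P(y\otimes b,y'\otimes b')=\langle y,y'\rangle\,\beta(b,b').
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:exact},
\[
 N(Q)=H^1\bigl(G_L\times T,\cS^1(\Pi(Q))\otimes\chi^{-1}\otimes\chi_L^{-1}(1)\bigr),
\]
and the coefficient module is \((V\otimes\chi_L^{-1})\)-isotypic for \(G_L\). Its \(G_L\)-cohomology is concentrated in degree one, by Lemma~\ref{lem:free} for \(\chi^{-1}\). Taking \(T\)-invariants gives the isomorphism. The formula for \(x^*\) holds because restriction commutes with cup products.

Up to sign, \(P(y\otimes b,y'\otimes b')\) is the trace of the product of
\[
 y^\tau\cup y'\in H^2(L,\bar\rho\otimes\bar\rho)
 \qquad\text{and}\qquad
 e(b\cup jb')\in H^3(\cY,\bar\rho\otimes\bar\rho).
\]
Since \(G_L\) has cohomological dimension two, only the image of the second class in
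\[
 H^3([Y_{\mathbb C_p}/T],\FF)\otimes\bar\rho\otimes\bar\rho=\bar\rho\otimes\bar\rho(-1)
\]
contributes. This image is \(G_{\Qp}\)-invariant, because \(b\) and \(jb'\) are defined over \(\Qp\). By Schur's lemma, it is a scalar multiple of the tensor dual to the determinant pairing. Up to a fixed sign, this scalar is the required \(\beta(b,b')\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write \(\bar A=A\otimes\FF\), \(\bar H=H\otimes\FF\) and \(\bar B=B(\FF)\). The space \(\bar B\) is finite-dimensional by Proposition~\ref{prop:injective}. Let \(B'\subset\bar B\) be the image of \(B(\cR)\).

Fix a basis \((y_k)\) of \(\bar H\). For \(a\in\bar A\), write
\[
 x_!a=\sum_ky_k\otimes b_k(a).
\]
The vector \(a\) lifts to \(A\), and \(x_!\) is natural in \(Q\). Hence \(b_k(a)\in B'\). Put \(\theta_a=[a,-]\). As \(a\) varies, these forms exhaust \(\bar A^*\). By Lemma~\ref{lem:N} and the perfectness of \(\langle\ ,\ \rangle\), the first formula of Proposition~\ref{prop:self} says that
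\begin{equation}\label{eq:adjoint}
 \sum_k\beta(b_k(a),b)\,y_k=\pm c(\theta_a\otimes b)\qquad(b\in\bar B).
\end{equation}
If \(\beta(B',b)=0\), then \(c(b)=0\) by \eqref{eq:adjoint}, and so \(b=0\). Thus \(\bar B\) embeds in the dual of \(B'\). It follows that \(B'=\bar B\) and that \(\beta\) is perfect.

Let \(H_0=c(\bar A^*\otimes\bar B)\). Since \(\beta\) is perfect, \eqref{eq:adjoint} gives \(x_!a\in H_0\otimes\bar B\) for all \(a\). If \(H_0\) were totally isotropic, then \(P(x_!a,x_!a')\) would vanish identically by Lemma~\ref{lem:N}. This contradicts the second formula of Proposition~\ref{prop:self}. So \(H_0\) is not totally isotropic.

Polarizing Proposition~\ref{prop:isotropy} in each variable gives an alternating form \(\lambda\) on \(B(\cR)\) with
\begin{equation}\label{eq:gram}
 \langle c(\theta\otimes b),c(\theta'\otimes b')\rangle=\det(\theta,\theta')\,\lambda(b,b').
\end{equation}
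It induces an alternating form \(\bar\lambda\) on \(B'=\bar B\), which is nonzero by the previous paragraph. The form \(\det\otimes\bar\lambda\) thus has rank at least four. As \(\dim\bar H=4\), we conclude that \(H_0=\bar H\) and that \(\bar\lambda\) has rank two. If \(b\) lies in the radical of \(\bar\lambda\), then \(c(\bar A^*\otimes b)\) is orthogonal to \(\bar H\), so \(b=0\) by Proposition~\ref{prop:injective}. Hence \(\dim\bar B=2\), and \(c:\bar A^*\otimes\bar B\to\bar H\) is an isomorphism.

Lift a basis of \(\bar B\) to \(b_1,b_2\in B(\cR)\). By Nakayama's lemma, the resulting map \(A^*\otimes\cR^2\to H\) is an isomorphism. It follows that \((b_1,b_2):Q^2\to B(Q)\) is injective for every \(Q\). By left exactness, the length of \(B(Q)\) is at most twice that of \(Q\), so this map is bijective. Therefore \(B(\Lambda)\) is free on \(b_1,b_2\) for every \(\Lambda\), and \(c:A^*\otimes B(\Lambda)\to H\otimes\Lambda\) is an isomorphism.

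Finally, \(\lambda(b_1,b_2)\) is a unit. Rescale \(b_1\) so that it equals \(1/2\). Then \eqref{eq:gram} reads \(\langle c(u),c(u)\rangle=\det u\).
\end{proof}

\section{Application to the Tunnell--Saito dichotomy}\label{sec:applications}

In this section, \(A\), \(B\) and \(H\) denote the specializations at a pair \((V,\chi)\) over \(\cO\), with \(p\) inverted. The results of \S\S\ref{subsec:completed}--\ref{subsec:nonvanishing} are applied with \(\bar r\) equal to the reduction of \(r_f\).

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
By \cite[Proposition 3.8]{BK}, the spaces \(H^1_f(L,V\otimes\chi_L^{\pm1})\) are exact annihilators of each other. They are exchanged by \(\tau\). Hence \(H^1_f(L,V\otimes\chi_L)\) is Lagrangian in \(H\). Now apply Theorem~\ref{thm:main} and \eqref{eq:rulings}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heegner}]
The formula is Proposition~\ref{prop:loc}. If \(\theta_\xi\ne0\), then Theorem~\ref{thm:main} shows that \(\loc_p\circ z_\xi\) is injective, with image the Lagrangian \(c(\theta_\xi\otimes B)\). The image of global cohomology contains this Lagrangian and is totally isotropic by Lemma~\ref{lem:reciprocity}. The two are therefore equal.
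\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Using the given prime \(\ell\), choose \(K\), \(i\) and \(q\) as in the proof of Proposition~\ref{prop:isotropy}.

Suppose that \(\chi\) occurs in \(\pi'_p\). Then \(f\) transfers to \(\mathbb B^\times\), so the \(f\)-eigenspace of \(\widetilde H^1[1/p]\) contains \(V^*\otimes\pi'_p\). By (a), (b) and the left exactness of \(\cS^1\), this eigenspace is a direct sum of copies of \(V^*\otimes\JL(V)\). Hence \(\JL(V)\) contains \(\pi_p'\). Let \(b_0\in B\) span its \(\chi\)-eigenline.

The class \(g_ni(b_0)\) comes from finite level. Choose a good prime \(v\) whose Hecke operator preserves the geometric components of the curve. Then \(T_v-v-1\) sends points to divisors of degree zero on each component, and it acts on our class by a nonzero scalar. After a finite extension, \(z_\xi(b_0)\) is therefore a combination of Kummer classes of points of the Jacobian. Its localization lies in \(H^1_f\) by \cite[Example 3.11]{BK}. By Lemma~\ref{lem:vatsal}, the forms \(\theta_\xi\circ g_ni\) span \(A^*\) after extension of scalars. Proposition~\ref{prop:loc} now gives \(c(A^*\otimes b_0)\subset H^1_f\). Both spaces have dimension two, so \((-)\) holds with the line \(Eb_0\).

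Suppose instead that \(\chi\) occurs in \(\pi_p\). By (a), \(\Pi(V)\) contains \(\pi_p\). Let \(a_0\in A\) span its \(\chi\)-eigenline. By Lemma~\ref{lem:vatsal}, there are \(n\) and \(\xi\) such that \(\theta=\theta_\xi\circ g_ni\) does not vanish on \(a_0\). This value is a toric period of a classical automorphic form. Hence \(L(f/K,\xi,1)\ne0\), by Waldspurger's theorem \cite{Wald}.

By \cite[Theorem A]{Nek}, this implies \(H^1_f(K,r_f\otimes\xi)[1/p]=0\), provided that \(f\) has no CM and there is \(g\in G_\QQ\smallsetminus G_K\) with the following properties: \(g\) fixes the field cut out by the inner twists of \(f\), and the eigenvalues of \(r_f(g)\) satisfy \(\lambda_1^2=1\ne\lambda_2^2\). Since \(f\) is special at \(\ell\), it has no CM and the image of \(r_f\) contains a nontrivial unipotent element. By the open image theorem of Ribet and Momose, recalled in \cite[Appendix B]{Nek}, this image then contains a conjugate of an open subgroup of \(\GL_2(\ZZ_p)\). Together with \eqref{eq:K}, this provides \(g\).

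The local cohomology vanishes away from \(p\). So a class \(z_\xi(b)\) whose localization at \(p\) lies in \(H^1_f\) belongs to the Selmer group, and is zero. By Proposition~\ref{prop:loc}, we obtain \(c(\theta\otimes B)\cap H^1_f=0\). Two Lagrangians from different families in \eqref{eq:rulings} always meet in a line. Hence \(H^1_f\) belongs to the family of \(c(\theta\otimes B)\), which is \((+)\).
\end{proof}

\begin{remark}
In the last case, we expect the line \(a\) of Corollary~\ref{cor:dichotomy} to be \(Ea_0\). The argument above determines only the family to which \(H^1_f\) belongs.
\end{remark}

\end{document}
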